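\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CP}{{\mathbb P}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\HH}{{\mathfrak H}}
\newcommand{\fl}{{\mathfrak l}}
\def\div{\operatorname{div}}
\def\ord{\operatorname{ord}}
\def\Nm{\operatorname{Nm}}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\Pic{\operatorname{Pic}}
\def\Hom{\operatorname{Hom}}
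\def\red{\operatorname{red}}
\def\vol{\operatorname{vol}}
\def\slo{\operatorname{sl}}

\title{A global form of the non-Archimedean Hodge-$\D$-conjecture for products of elliptic curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E_1$ and $E_2$ be any two elliptic curves over a totally real field $F$, and let $v$ be a place of bad semi-stable reduction of their product. We show that the map
$$\partial_v:CH^2(E_1\times E_2,1)\otimes\Q\longrightarrow PCH^1(\XX_v)$$
is surjective even when restricted to elements which are defined over $F$ and integral at every other finite place. For non-isogenous curves with split multiplicative reduction, Sreekantan proved surjectivity over the local field and left the global problem open. Over $\Q$ we deduce the weak $S$-integral Beilinson conjecture for $h^1(E_1)\otimes h^1(E_2)$ at $s=1$, when the curves are not geometrically isogenous and $S$ consists of bad semi-stable primes.
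\end{abstract}

\section{Introduction}

Let $E_1$ and $E_2$ be elliptic curves over a number field $F$ and let $X=E_1\times E_2$. At a finite place $v$ where both curves are semi-stable there is a boundary map
$$\partial_v:CH^2(X,1)\otimes\Q\longrightarrow PCH^1(\XX_v),$$
the analogue at $v$ of the real regulator. The $S$-integral form of Beilinson's conjectures predicts the following.
\begin{quote}
$(\mathrm G_v)$ Every element of $PCH^1(\XX_v)$ is the boundary of an element of $CH^2(X,1)\otimes\Q$ which is defined over $F$ and integral at all finite places other than $v$.
\end{quote}
Our main result, Theorem \ref{main}, is that {\em $(\mathrm G_v)$ holds for all $E_1$ and $E_2$ over all totally real fields $F$, at every bad semi-stable place $v$}. The curves are not assumed to be modular. Two dimensions of $PCH^1(\XX_v)$ always come from decomposable elements, and the rest depends on the reduction.
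\begin{itemize}
\item If both curves have good reduction, there is nothing more unless the reductions are isogenous. In that case we do not prove $(\mathrm G_v)$.
\item If exactly one curve has good reduction, there is nothing more.
\item If both have multiplicative reduction, there is a third dimension when both are split or both are non-split. This is the case which requires new elements.
\end{itemize}

Over a local field, surjectivity was proved by Spie{\ss} \cite{spie} in the first case and by Sreekantan \cite{sr1} in the split multiplicative case; see \cite{sr2,sr3} for other Abelian surfaces. Their elements, when spread out over a number field, may have a boundary at other places. Globally, Flach \cite{flac} and Mildenhall \cite{mild} treated the good primes for isogenous curves over $\Q$. The case of non-isogenous curves over $\Q$ at a multiplicative prime is raised in \cite[\S4]{sr1}. Beilinson's elements \cite{beil} do not settle it, since Scholl \cite{sch1,sch2} showed that they are integral everywhere when the curves are not geometrically isogenous.

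Like those of Beilinson, Flach and Mildenhall, our elements lie on Hecke correspondences. We work on a Shimura curve and replace modular units by functions whose divisors consist of CM points. The argument is indirect. If the required element did not exist, linear algebra would give a function on the points of $X$, and its values at CM points would be the coefficients of a Hilbert--Siegel modular form $A$. We compute the Petersson product of $A$ with a Yoshida lift in two ways. A symmetry shows that it is zero, while the positivity of the Laplacian on the dual graph at $v$ shows that it is positive.

Several ingredients are due to others. The modularity of CM divisors is the Gross--Kohnen--Zagier theorem in the form given by Yuan, Zhang and Zhang \cite{yzz}. Its use for the Fourier--Jacobi coefficients of a series of codimension two cycles is due to W.~Zhang \cite{zhan}. The automatic convergence of such series was proved by Bruinier and Raum \cite{brra}, following work of Aoki and of Ibukiyama, Poor and Yuen; we adapt the proof of Pollack \cite{poll}. We also use the Rankin--Selberg integral of Kohnen and Skoruppa \cite{kosk} and the non-vanishing method of Vatsal and Cornut \cite{vats,cova}.

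Section 2 recalls the boundary map and proves two facts about Siegel modular forms. In Section 3 we express the boundary as an integral over a graph, compute it on Shimura curves, and prove the theorem. Section 4 contains the application to $L$-values.

\section{Preliminaries}

\subsection{The group PCH and the boundary map}

All Chow groups are tensored with $\Q$ from now on. A {\em precycle} on a smooth projective surface $X$ is a $\Q$-linear combination $\sum(C_j,f_j)$ of curves on $X$ with non-zero rational functions. It is a {\em cycle} if $\sum\div f_j=0$, and $CH^2(X,1)$ is the space of cycles modulo tame symbols. If $\phi:C\to X$ is a morphism from a smooth projective curve and $f$ is a function on $C$, we write $(\phi,f)$ for the precycle obtained by taking the norm of $f$ to $\phi(C)$.

Suppose $X$ is defined over a $p$-adic field and $\XX$ is a regular proper model with special fibre $Y$. Then $PCH^1(Y)$ is the subspace of $CH_1(Y)$ of classes having intersection number $0$ with every component of $Y$. For a strictly semi-stable model this agrees with the definition in \cite{sr1}, which is based on \cite{cons}, because zero-cycles of degree $0$ on a component are torsion. The boundary $\partial$ of a precycle is the vertical part of $\sum\div_{\bar C_j}f_j$, where $\bar C_j$ is the closure in $\XX$. It induces a map $CH^2(X,1)\to PCH^1(Y)$.

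\subsection{Formal Fourier--Jacobi series}

Let $F$ be totally real of degree $d$, with ring of integers $\OO$ and different $\mathfrak d$. For a finite set $S$ of finite places, let $\OO_{(S)}$ be the ring of elements integral at $S$. We write $T=[m,b,n]$ for the binary form $mX^2+bXY+nY^2$, and $e(n\tau)=\exp(2\pi i\sum n_j\tau_j)$ for $\tau\in\HH^d$. A function $A$ on totally positive definite forms gives a formal series
$$A=\sum_T A(T)\,e(n\tau+bz+m\tau')=\sum_m A_m(\tau,z)\,e(m\tau').$$
All weights are parallel, and Petersson products are divided by the covolume.

The results of \cite{brra,poll} start from expansions at all zero-dimensional cusps. We will have only one, so we prove the version we need.

\begin{prop}\label{conv}
Suppose $A$ is supported on a lattice and is invariant under a congruence subgroup $\Lambda$ of $GL_2(\OO)$. Suppose that for each $\gamma\in GL_2(\OO_{(S)})$ there is an $N$ such that all the Fourier--Jacobi coefficients of $A^\gamma(T)=A(T\circ\gamma)$ are Jacobi cusp forms of weight $2$ invariant under $\Gamma(N)\subset SL_2(\OO)$. Then $A$ converges to a modular form of weight $2$ for a subgroup of finite index in $Sp_4(\OO)$.
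\end{prop}

\begin{proof}
Fix $\gamma$. The implied constants below do not depend on $m$. Put $\delta=n-b^2/4m$. After enlarging $N$, the forms in the support of $A^\gamma$ have coefficients in $N^{-1}\mathfrak d^{-1}$, and $A^\gamma(T)$ depends only on $m$, $\delta$ and $b$ modulo $2mN\OO$. The theta decomposition of $A^\gamma_m$ gives a vector $\mathbf f$ of $O(\Nm m)$ cusp forms of weight $3/2$,
$$f_b=\sum_nA^\gamma([m,b,n])\,e(\delta\tau),\qquad b\in N^{-1}\mathfrak d^{-1}/2mN\OO .$$
It transforms under $\Gamma(N)$ by unitary matrices. So $y^{3/4}\|\mathbf f(\tau)\|$ is invariant, where $y=\prod\operatorname{Im}\tau_j$.

Choose standard neighbourhoods of the cusps of $\Gamma(N)$ and a compact set $\Omega\subset\HH^d$ whose image contains their complement. Let $\mu=\max_\Omega\|\mathbf f\|$. At a cusp $g\infty$, the function $\|\mathbf f|g\|$ is plurisubharmonic, is invariant under the stabilizer and tends to $0$. By the maximum principle it is $O(\mu)$ on the chosen neighbourhood. A point equivalent to $\tau$ has height $O(y+y^{-1})$ at any cusp, so
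\begin{equation}\label{sup}
\|\mathbf f(\tau)\|\ll\mu\,(1+y^{-3/2})\quad\text{on }\HH^d .
\end{equation}
Computing a Fourier coefficient at $\operatorname{Im}\tau=1/\delta$ gives $|A^\gamma(T)|\ll\mu(1+\Nm\delta)^{3/2}$.

Fix a ball $W$ in the region where all $\operatorname{Im}\tau_j>2$. Suppose $\mu\neq0$. Pairing $\mathbf f/\mu$ with a suitable unit vector gives a holomorphic function whose maximum modulus on $\Omega$ is $1$. By \eqref{sup} these functions form a normal family as $m$ varies, and no limit of them vanishes identically on $W$. Hence $\mu\ll\sup_W\|\mathbf f\|$.

Parseval's formula at $\operatorname{Im}\tau=1$ gives $\sum_{b,n}|A^\gamma(T)|^2e^{-4\pi\Tr\delta}\ll\mu^2$. For each $b$ the exponents $\delta$ lie in one coset of a fixed lattice. By Cauchy--Schwarz, the terms with $\Tr\delta>R$ therefore contribute at most $\epsilon(R)\mu$ to $\|\mathbf f\|$ on $W$, where $\epsilon(R)\to0$ uniformly in $m$. Fixing a large $R$, we obtain
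\begin{equation}\label{sturm}
|A^\gamma([m,b,n])|\ll(\Nm m)^{1/2}(1+\Nm\delta)^{3/2}\max_{\Tr\delta'\le R}|A^\gamma([m,b',n'])| .
\end{equation}

Put $|T|=\Nm(m\delta)$ and $\beta(x)=\max_{|T|\le x}|A(T)|$. This is finite, since only finitely many $\Lambda$-classes occur. By Minkowski's theorem, $T$ takes a value of norm $O(|T|^{1/2})$ at a non-zero vector of $\OO^2$. The group $\Lambda$ has finitely many orbits on $\CP^1(F)$, and $GL_2(\OO_{(S)})$ has one. So every non-zero $A(T)$ equals some $A^\gamma(T')$, where $\gamma$ lies in a fixed finite set, $|T'|\ll|T|$, and the first coefficient of $T'$ satisfies $1\ll\Nm m\ll|T|^{1/2}$. Now \eqref{sturm} gives
$$\beta(x)\le Cx^2\beta(Cx^{1/2})\qquad(x\ge1),$$
and by induction $\beta(x)\ll x^5$. Thus the series converges.

Its sum is invariant under $\Lambda$ and under a congruence subgroup of the copy of $SL_2$ acting on $\tau$. Taking $\gamma$ to interchange the variables, the same holds for the copy acting on $\tau'$. These groups and their commutators give all root elements of $Sp_4$ of some level. By a theorem of Tits \cite{tits}, such elements generate a subgroup of finite index. Holomorphy at the cusps follows from Koecher's principle.
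\end{proof}

\begin{lem}\label{rankin}
Let $A$ and $\Theta$ be Hilbert--Siegel modular forms of degree $2$ and weight $2$, with $\Theta$ cuspidal. If $\langle A_m,\Theta_m\rangle\ge0$ for all totally positive $m$, then $\langle A,\Theta\rangle\ge0$.
\end{lem}

\begin{proof}
We argue as in \cite{kosk}. Put $t=\operatorname{Im}\tau'-(\operatorname{Im}z)^2/\operatorname{Im}\tau\in\R_{>0}^d$. Let $E(s)$ be the Eisenstein series formed from $(\Nm t)^s$ along the Klingen parabolic, for an arithmetic group fixing both forms. It converges for $s>2$ and has a simple pole at $s=2$ whose residue is a positive constant \cite{lang}. Since $\Theta$ is rapidly decreasing, $\langle E(s)A,\Theta\rangle$ can be unfolded for $s>2$. The integral over the variables other than $t$ is a positive multiple of
$$\sum_m e^{-4\pi\Tr(mt)}\langle A_m,\Theta_m\rangle\ge0 .$$
So $\langle E(s)A,\Theta\rangle\ge0$. Multiply by $s-2$ and let $s\to2$.
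\end{proof}

\section{Products of Elliptic Curves}

Let $X=E_1\times E_2$, with the involutions $\iota_1=(-1,1)$ and $\iota_2=(1,-1)$. We call a class {\em odd} if both act on it by $-1$.

\subsection{Regular models}\label{models}

Let the $E_i$ be semi-stable over a $p$-adic field $L$ with uniformizer $\varpi$, and let $\E_i$ be their minimal regular models. The product $\E_1\times\E_2$ is regular unless both reductions are multiplicative. In that case we resolve its double points, either by blowing them up as in \cite{sr1} or by small resolutions. Call the resulting model $\XX$. Put
$$\bar\E_1=\partial(E_1\times0,\varpi),\qquad\bar\E_2=\partial(0\times E_2,\varpi).$$

If both reductions are good, then $PCH^1(Y)=\Pic(Y)\otimes\Q$. It is the direct sum of $\Q\bar\E_1\oplus\Q\bar\E_2$ and its odd part, which is the space of homomorphisms between the two reductions.

If only $E_1$ has good reduction, $CH_1(Y)$ is spanned by $\bar\E_1$ and the components of $\bar\E_2$, so $\iota_1$ acts trivially on it. The intersection form on the components of the fibre of $\E_2$ has the whole fibre as its radical. Hence $PCH^1(Y)$ is spanned by $\bar\E_1$ and $\bar\E_2$. The same holds with the curves interchanged.

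Now let $E_i=\G_m/q_i^\ZZ$ be Tate curves and $k_i=\ord q_i$. The valuation gives maps $t_i:E_i^{an}\to\R/k_i\ZZ$; put $t=(t_1,t_2)$. Given $\phi:C\to X$ and $f$, choose a skeleton $\Sigma$ of $C_{\C_p}$, that is, the metrized dual graph of a semi-stable model, such that the zeros and poles of $f$ retract to vertices. Write $\slo_o$ for the sum of the outgoing slopes of a function at a vertex $o$. The map $t\circ\phi$, which we also call $t$, factors through $\Sigma$, is affine on edges and has $\slo_o(t)=0$. The function $\ord f$ is affine on edges, and
\begin{equation}\label{slope}
\slo_o(\ord f)=-\sum_{P\mapsto o}\ord_P(f).
\end{equation}
For a rational quadratic form $Q(t_1,t_2)$, define
$$r_Q(\phi,f)=\int_\Sigma(\ord f)\;Q\Big(\frac{dt}{ds}\Big)\,ds .$$
This is the counterpart of the integral $\int\log|f|\,\omega$ which gives the real regulator.

\begin{prop}\label{local}
The number $r_Q(\phi,f)$ is rational and defines a linear form on precycles. There is a perfect pairing between $PCH^1(Y)$ and the space of forms $Q$ under which $\partial\xi$ and $Q$ pair to $2r_Q(\xi)$, for every cycle $\xi$.
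\end{prop}

\begin{proof}
The formal completion of $\XX$ is the quotient by $k_1\ZZ\oplus k_2\ZZ$ of the toric formal scheme attached to a periodic triangulation of $\R^2$. The components of its special fibre are toric surfaces $Y_o$, of multiplicity $m_o$, indexed by the vertices. A rational function $\rho$ on the vertices, extended affinely to the triangles, gives a divisor $D_\rho=\sum\rho(o)m_oY_o$. This divisor is numerically trivial exactly when $\rho$ is affine.

A linear form on $CH_1(Y)$ is given on each $Y_o$ by such a function on the star of $o$, unique up to an affine function. The values of the form on the double curves prescribe how these functions bend along the edges. As $\R^2$ is simply connected, they glue to a function $\rho$ which changes by an affine function under each period. Let $\tilde Q$ be the piecewise affine function which agrees with $Q$ at the vertices. Then $\rho$ is the sum of an affine function, a periodic function and $\tilde Q$, for a unique $Q$. Periodic functions give the intersection numbers with the components of $Y$. Therefore $(Z,Q)\mapsto D_{\tilde Q}\cdot Z$ is a perfect pairing on $PCH^1(Y)$.

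Take $\Sigma$ to come from a regular semi-stable model which maps to $\XX$, over an extension of $L$. By the projection formula,
$$D_{\tilde Q}\cdot\partial(\phi,f)=\sum_o(\ord f)(o)\,\slo_o(\tilde Q\circ t).$$
The function $Q-\tilde Q$ is periodic, so $g=(Q-\tilde Q)\circ t$ is a function on $\Sigma$. It satisfies $g''=2Q(dt/ds)$ on edges, and $\slo_o(g)=-\slo_o(\tilde Q\circ t)$ because $\slo_o(t)=0$. Integrating by parts twice and using \eqref{slope}, we get
$$2r_Q(\phi,f)=D_{\tilde Q}\cdot\partial(\phi,f)-\sum_P\ord_P(f)\,(Q-\tilde Q)(t(P)).$$
The right side is rational and depends only on the precycle. Its last term cancels in a cycle.
\end{proof}

Put $r=r_{t_1t_2}$. Since $r_Q(E_1\times0,\varpi)=k_1Q(1,0)$, and similarly for $E_2$, the classes $\bar\E_1,\bar\E_2,\partial\xi$ form a basis of $PCH^1(Y)$ exactly when $r(\xi)\ne0$. The involutions change the sign of $r$ and preserve $r_{t_1^2}$ and $r_{t_2^2}$. So an odd class $\xi$ has $\partial\xi=0$ exactly when $r(\xi)=0$.

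In general a curve $E_i$ with multiplicative reduction is the twist of a Tate curve by an unramified character $\epsilon_i$ with $\epsilon_i^2=1$. One obtains $PCH^1(Y)$ by taking Galois invariants, and Galois acts on $t_i$ through $\epsilon_i$. The above remains true if $\epsilon_1=\epsilon_2$. Otherwise $\bar\E_1$ and $\bar\E_2$ span $PCH^1(Y)$.

Over a number field $F$, we call $\xi$ {\em integral at $w$} if $\partial\xi_L=0$ for every finite extension $L/F_w$ over which both curves are semi-stable. By the descriptions just given, for an odd class it is enough to check this for one such $L$.

\subsection{Shimura curves on products of elliptic curves}\label{shimura}

Let $F$ be totally real and let $S$ be the set of places where both curves have multiplicative reduction. Until Section \ref{surj} we assume:
\begin{quote}
$(*)$ The curves $E_1,E_2$ are modular, are not isogenous over $\bar F$, and have good or split multiplicative reduction everywhere. The degree $[F:\Q]$ is even and $|S|$ is odd.
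\end{quote}
For $w\in S$ we write $r_w$ for the form $r$ over $F_w$, $k_w$ for the residue field and $q_w$ for its order. We fix embeddings $\bar F\subset\C_w$.

Let $B$ be the quaternion algebra ramified at $S$ and at all real places but one. Let $\A_f$ be the finite adeles of $F$ and $\A$ the finite adeles away from $S$. Put $\B=B\otimes\A\simeq M_2(\A)$ and $\G=\B^\times/\A^\times$. For a compact open subgroup $H\subset\G$ there is a Shimura curve $M_H$, smooth, projective and connected over $F$, with
$$M_H(\C)=B^\times\backslash(\C-\R)\times\G/H .$$
We take $H$ small enough to have torsion-free projection at some place. The transition maps are then \'etale, and $\G$ acts on the right on $M=\varprojlim M_H$.

For $w\in S$, let $D_w$ be the totally definite algebra with finite ramification $S-\{w\}$, and let $\HH_w=\C_w-F_w$. The theorem of \v Cerednik and Drinfeld (see \cite{vars}) gives analytic isomorphisms
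$$M_H(\C_w)=D_w^\times\backslash\HH_w\times\G/H ,$$
compatible with $\G$ for a suitable identification $D_w\otimes\A=\B$. Replacing $\HH_w$ by the Bruhat--Tits tree gives a skeleton $\Sigma_w$ with edges of length $1$. Let $\red_w$ be the retraction onto it. We write $\nu$ for reduced norms, and call a function on the vertices {\em cuspidal} if it is orthogonal to all functions which factor through $\nu$. On cuspidal functions the Laplacian $\Delta_w=q_w+1-T_w$ has eigenvalues in $(0,2q_w+2]$.

By modularity there are non-constant $F$-morphisms $\phi_i^0:M_{H_0}\to E_i$, with $H_0$ maximal at every place where both curves are good. They can be chosen so that, as functions with values in $E_i(\bar F)\otimes\Q$, they satisfy $T_\fl\phi_i^0=a_\fl(E_i)\phi_i^0$ for almost all $\fl$; see \cite[Chapter 3]{yzzb}. Let $\Pi_i$ be the $\Q$-span of the $\G$-translates of this function. A {\em Hecke curve} on $X$ is the image of a map
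$$P\mapsto(\pm\phi_1^0(Pg_1),\pm\phi_2^0(Pg_2)),\qquad g_1,g_2\in\G .$$
Let $\PP$ be the space of precycles over $F$ supported on Hecke curves and on fibres of the two projections. It is stable under $\iota_1$ and $\iota_2$.

\begin{lem}\label{integral}
An odd cycle in $\PP$ is integral at every finite place $w\notin S$.
\end{lem}

\begin{proof}
By Section \ref{models} we may assume that both curves are good at $w$. It suffices to show that every component of the reduction of a curve in the support induces the zero homomorphism from the reduction of $E_1$ to that of $E_2$. This is clear for fibres.

Up to signs, a Hecke curve is the image of a Hecke correspondence on a Shimura curve for $B^\times$ whose level is small and is maximal at $w$. By Carayol \cite{cara}, this Shimura curve has a smooth proper model at $w$ on which the correspondences prime to $w$ are finite \'etale. Moreover $T_w$ reduces to the sum of the graph of Frobenius and its transpose, up to automorphisms prime to $w$. Any Hecke correspondence is contained in a composite of copies of $T_w$ and a correspondence prime to $w$. So every component of its reduction is the image, under some $\mathrm{Fr}^a\times\mathrm{Fr}^b$, of a component $Z$ of the reduction of a correspondence prime to $w$. The curve $Z$ lifts to characteristic $0$, and $\Hom_{F_w}(E_1,E_2)=0$. Hence $Z$ induces the zero homomorphism. So does its image, since Frobenius commutes with the reductions of the $\phi_i^0$.
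\end{proof}

Let $w\in S$ and $\phi_i\in\Pi_i$. The slope of $t_i\circ\phi_i$ along an oriented edge $e$ of $\Sigma_w$ is a rational number $c_i(e)$. It depends linearly and $\G$-equivariantly on $\phi_i$, and its sum over the edges leaving any vertex is $0$. For $\phi_i=\phi_i^0$ the function $c_i$ is non-zero, since $\phi_i^0$ is surjective. Put
$$\psi_w(o)=\sum_{e\text{ leaving }o}c_1(e)c_2(e).$$
By Faltings' theorem and $(*)$, the Hecke eigenvalues of $c_1$ differ from those of every quadratic twist of $c_2$. Hence $\psi_w$ is cuspidal. Let $u_w$ be the cuspidal function with
\begin{equation}\label{laplace}
2\Delta_wu_w=\psi_w .
\end{equation}
If the zeros and poles of $f\in F(M_H)^\times$ retract to vertices, then by \eqref{slope}
\begin{equation}\label{green}
\int_{\Sigma_w}(\ord f)\,c_1c_2\,ds=\frac12\sum_o(\ord f)(o)\,\psi_w(o)=\sum_P\ord_P(f)\,u_w(\red_wP).
\end{equation}
When $\phi=(\phi_1,\phi_2)$ is a morphism, the left side is $r_w(\phi,f)$.

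\subsection{Special points and Jacobi forms}

For a geometric point $P$ of $M$, let $K_P\subset\B$ be the $F$-span of the elements of $\B^\times$ of trace $1$ which fix $P$. If $P=[z,g]$ in the complex or in a $w$-adic uniformization, then $K_P=g^{-1}Kg$, where $K^\times$ is the stabilizer of $z$ in $B^\times$ or $D_w^\times$. So $K_P$ is $F$ or a CM field, and $K_P^\times$ fixes $P$. The definition shows that $K_P$ is unchanged when $P$ is replaced by a conjugate over $F$. In particular the points with $K_P\neq F$, which are countable at each level, are algebraic.

Call $P$ {\em special} if $K_P$ is a CM field inert at all places of $S$. Special points retract to vertices of every $\Sigma_w$. Let $\D_H$ be the space of $F$-rational divisors on $M_H$, with real coefficients, which are supported on special points.

Call $T=[m,b,n]$ {\em admissible} if it is totally positive definite and, at each $w\in S$, is integral with anisotropic reduction. Put
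$$K_P(T)=\{\alpha\in K_P:\ \tr\alpha=b/m,\ \det\alpha=n/m\}$$
if $T$ is admissible, and $K_P(T)=\emptyset$ otherwise. For a real Schwartz function $\varphi$ on $\B$ which is invariant under conjugation by $H$, put
$$Z(T,\varphi)=\vol(H)\sum_{P\in M_H(\bar F)}\ \sum_{\alpha\in K_P(T)}\varphi(\alpha)\,[P]\ \in\D_H .$$
Here the inner sum is computed at any lift of $P$ to $M$. For a linear form $a$ on $\D_H$, put
$$J_m(a,\varphi)=\sum_{b,n}a\big(Z([m,b,n],\varphi)\big)\,e(n\tau+bz).$$
If $a$ comes from a function on special points, this does not change when $H$ shrinks.

We say that $a$ has {\em Picard type} if it comes from a linear form on $\Pic(M_H)\otimes\R$ which kills the canonical class $\omega$. We say it has {\em type $w$} if it is $u\circ\red_w$ with $u$ cuspidal. In both cases $a$ is a finite sum of Hecke eigenvectors $a^\sigma$ of the same type. By the Jacquet--Langlands correspondence they are indexed by cuspidal representations $\sigma$ of $PGL_2$ over $F$, and:
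\begin{itemize}
\item for Picard type, $\sigma$ is Steinberg at every place of $S$;
\item for type $w$, $\sigma$ is unramified at $w$ and Steinberg at the other places of $S$.
\end{itemize}

\begin{prop}\label{jacobi}
Let $m$ be totally positive and a unit at $S$, and let $a$ and $a'$ each have one of these types.
\begin{enumerate}
\item $J_m(a,\varphi)$ is a Jacobi cusp form of weight $2$ and index $m$. It is invariant under $\Gamma(N)$, where $N$ depends only on $S$ and on the stabilizer of $\varphi$ in $SL_2(\A)$ for the Weil representation of $(\B,m\det)$.
\item If $\sigma\ne\sigma'$, then $J_m(a^\sigma,\varphi)$ and $J_m(a'^{\sigma'},\varphi')$ are orthogonal for all $\varphi$ and $\varphi'$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $a$ has Picard type. Let $\varphi_S$ be the characteristic function of the elements of $\prod_{w\in S}B_w$ whose characteristic polynomial is integral with irreducible reduction at each $w$. Decompose $B=F\oplus B^0$ by the trace. Write $\varphi\otimes\varphi_S=\sum\varphi_j'\otimes\varphi_j''$, where the $\varphi_j'$ are the characteristic functions of distinct cosets of a compact open subgroup of $\A_f$. Then
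\begin{equation}\label{thetadec}
J_m(a,\varphi)=\sum_jg_j(\tau)\sum_{s\in F}\varphi'_j(s)\,e(ms^2\tau+2msz).
\end{equation}
Up to a common constant, $g_j$ is the result of applying $a$ to Kudla's generating series of divisors for $(B^0,m\nu)$ and $\varphi''_j$.

The theorem of \cite{yzz} says that, after applying any linear form on the Picard group, this series is a holomorphic form of weight $3/2$ which depends equivariantly on $\varphi_j''$ for the Weil representation. Its constant terms at all cusps are multiples of $a(\omega)=0$. So \eqref{thetadec} is a Jacobi cusp form which depends equivariantly on $\varphi\otimes\varphi_S$. Changing the unit $m$ conjugates the Weil representation at $S$ by an integral diagonal matrix. Hence $\varphi_S$ is fixed by a principal congruence subgroup independent of $m$. This gives (1).

For type $w$, replace $B$ by $D_w$ and restrict the component of $\varphi_S$ at $w$ to $M_2(\OO_w)$. A matrix whose characteristic polynomial is integral with irreducible reduction fixes exactly one vertex of the tree, and both of its fixed points in $\HH_w$ retract to that vertex. So the $w$-adic uniformization gives \eqref{thetadec} again, where now $g_j$ is, up to a common constant, the theta lift of $u$ for the definite space $(D_w^0,m\nu)$. It is equivariant in $\varphi''_j$, and its constant terms are multiples of $\sum_ou(o)=0$.

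For (2), note that all these ternary spaces agree away from $S$. At almost every $\fl$, Eichler's commutation relation \cite{howe} gives an element of the spherical Hecke algebra of the metaplectic group which acts on the unramified Schwartz function as $T_\fl$ does. This is a normal operator, and the forms $g_j$ attached to $a^\sigma$ are eigenvectors of it with eigenvalue $a_\fl(\sigma)$. By strong multiplicity one, the forms attached to $\sigma$ and $\sigma'$ are orthogonal. Finally, using the same cosets for both series and integrating over $z$, the Petersson product of two series \eqref{thetadec} is a multiple of $\sum_j\langle g_j,g'_j\rangle$.
\end{proof}

\subsection{A theta lift}

Let $a_x(P)$ be a function of $x\in\B^\times$ and a special point $P$ of $M$. In our two examples it is a fixed function of $P$ and of the pair consisting of $\phi_1$ and the translate of $\phi_2$ by $x$. For a real Schwartz function $\Phi$ on $\B^2$ and sufficiently small $H$, put
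\begin{equation}\label{series}
I(a,\Phi)(T)=\vol(H)\sum_{P\in M_H(\bar F)}\ \sum_{\alpha\in K_P(T)}\ \int_{\det x=m}\Phi(x,\alpha x)\,a_x(P)\,dx .
\end{equation}
Here $dx$ is the translate of a fixed Haar measure on $SL_2(\A)$. Since $\det(Xx+Y\alpha x)=T(X,Y)$, this function of $T$ is supported on a lattice. Its Fourier--Jacobi coefficients are
\begin{equation}\label{fj}
I(a,\Phi)_m=\int_{\det x=m}J_m(a_x,\Phi_x)\,dx,\qquad\Phi_x(\alpha)=\Phi(x,\alpha x),
\end{equation}
and each of these integrals is a finite sum.

Let $\gamma=\left(\begin{smallmatrix}p&p'\\q&q'\end{smallmatrix}\right)\in GL_2(\OO_{(S)})$ and put $\Phi^\gamma(x,y)=\Phi((x,y)\gamma)$. Then $\gamma$ preserves admissibility, and $\alpha\mapsto(p'+q'\alpha)/(p+q\alpha)$ is a bijection from $K_P(T)$ to $K_P(T\circ\gamma)$. The substitution $x\mapsto(p+q\alpha)x$ preserves the measures. Hence
\begin{equation}\label{symm}
I(a,\Phi)(T\circ\gamma)=\vol(H)\sum_P\sum_{\alpha\in K_P(T)}\int_{\det x=m}\Phi^\gamma(x,\alpha x)\,a_{(p+q\alpha)x}(P)\,dx .
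\end{equation}

Fix $v\in S$ and put $D=D_v$. For $\phi_i\in\Pi_i$, let $\psi_{v,x}$ be the function $\psi_v$ attached to $\phi_1$ and the translate of $\phi_2$ by $x$, composed with $\red_v$. That is,
$$\psi_{v,x}(P)=\sum_{e\text{ leaving }\red_vP}c_1(e)\,c_2(ex).$$
Define $\Theta=I(\psi_v,\Phi)$.

We may view $c_i$ as a function on $D^\times\backslash(D\otimes\A_f)^\times$ which is invariant under the Iwahori subgroup $I_v\subset GL_2(\OO_v)$. It lies in the automorphic representation $\pi_i$ attached to $E_i$, which is Steinberg at $v$ and trivial at the other places of $S$. The space $\pi_i^{I_v}$ is irreducible under $\G$, so it is spanned over $\C$ by these rational-valued functions.

\begin{lem}\label{theta}
The series $\Theta$ is a Hilbert--Siegel cusp form of weight $2$. There are $q_v+1$ matrices $\gamma\in SL_2(\OO)$, each with $\Phi^\gamma=\Phi$, such that $\sum_\gamma\Theta^\gamma=0$.
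\end{lem}

\begin{proof}
The group $SO(D)$ consists of the pairs $h=(h_1,h_2)$ of equal norm, modulo the centre, and acts by $h^{-1}x=h_1^{-1}xh_2$. Let $\Phi_S$ be the characteristic function of the pairs $(x,y)$ in $\prod_{w\in S}(D\otimes F_w)^2$ such that $\nu(Xx+Yy)$ is integral with anisotropic reduction at each $w$, $x_v\in I_v$ and $y_v\in M_2(\OO_v)$. Consider the theta lift to $Sp_4$, as in Yoshida \cite{yosh}, whose $T$-th coefficient is
$$\int_{SO(D)(F)\backslash SO(D)(\A_f)}c_1(h_1)c_2(h_2)\sum_{\substack{x,y\in D\\ \nu(Xx+Yy)=T}}(\Phi\otimes\Phi_S)(h^{-1}x,h^{-1}y)\,dh .$$
The elements of $D$ of norm $m$ form a single orbit, say of $x_0$, with stabilizer $D^\times/F^\times$. Unfold, write $y=\beta x_0$, and use the coordinates $h_1$ and $x=h^{-1}x_0$. Then $h^{-1}y=(h_1^{-1}\beta h_1)x$ and $c_2(h_2)=c_2(h_1x)$. The integral over the components of $x$ at $S$ gives a constant independent of $m$. The remaining condition at $v$ says that $\beta$ fixes the origin of the edge given by $h_1$. What is left is \eqref{series} in the $v$-adic uniformization. So $\Theta$ is a constant multiple of this lift.

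For any Schwartz function, the singular coefficients of the lift factor through invariant pairings of $\pi_1$ with $\pi_2$. These vanish, so the lift is cuspidal.

The stabilizer of $\Phi$ has level prime to $v$. We can therefore choose matrices $\gamma$ in it whose first columns $(p,q)$ represent $\CP^1(k_v)$. For $\alpha\in K_P(T)$, the elements $p+q\alpha$ represent the non-split torus of $PGL_2(k_v)$, which permutes the edges leaving $\red_vP$ simply transitively. So $\sum_\gamma c_2(e(p+q\alpha)x)=0$ for each such edge $e$. Now apply \eqref{symm}.
\end{proof}

To show that $\Theta$ can be made non-zero we use the following case of \cite[Corollary 2.10]{cova}. A hat denotes tensor product with $\A_f$.

\begin{thm}[Cornut and Vatsal]\label{cv}
Let $K\subset D$ be a CM field, $\fl$ a finite place where $D$ splits, and $H'\subset\hat D^\times$ compact open. Let $\delta_1,\dots,\delta_n\in\hat K^\times$ have $\fl$-components which are distinct modulo $K^\times F_\fl^\times$. Consider
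$$\nu:D^\times\backslash\hat D^\times/H'\longrightarrow F_+^\times\backslash\hat F^\times/\nu(H').$$
For $g\in GL_2(F_\fl)$ outside a set which is compact modulo $K_\fl^\times$, the set of tuples $(\delta_1tg,\dots,\delta_ntg)$, $t\in\hat K^\times$, is a union of fibres of $\nu\times\dots\times\nu$.
\end{thm}

\begin{prop}\label{nonzero}
One can choose $\phi_1$, $\phi_2$ and $\Phi$ so that $\Theta\ne0$.
\end{prop}

\begin{proof}
Choose a CM extension $K/F$ which is inert at $S$ and split at the other bad places. Embed it in $D$ with $\OO_{K,v}\subset M_2(\OO_v)$, and let $\T$ be the torus $K^\times/F^\times$. For a character $\chi$ of $[\T]=\T(F)\backslash\T(\A_f)$, put $P_\chi(c)=\int_{[\T]}c(t)\chi(t)\,dt$. We first find one $\chi$ such that $P_\chi$ is non-zero on both $\pi_1^{I_v}$ and $\pi_2^{I_v}$.

Choose a good place $\fl$, inert in $K$, with $F_\fl=\Q_\ell$ and $\ell\nmid2(q_v+1)$. Let $C$ be the maximal compact subgroup of $\T(\A_f^\fl)$. Let $\chi_0$ be a non-trivial character of $C$ which factors through the quotient of order $q_v+1$ of $\T(F_v)$. The group $\GG=[\T]/\ker\chi_0$ is the product of its finite torsion subgroup $\GG_0$ and a group $\Gamma\simeq\ZZ_\ell$. The group $C/\ker\chi_0$ embeds in $\GG_0$. Extend $\chi_0$ to a character of $\GG_0$ of order prime to $\ell$.

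If $t\in\T(\A_f^\fl)$ has torsion image in $\GG$, then a power of $t$ lies in $C$, so $t\in C$. Hence representatives $\delta_1=1,\dots,\delta_n$ of $\GG_0/C$ satisfy the hypothesis of Theorem \ref{cv}.

Let $\Gamma_k$ be the image in $\GG$ of $(\ZZ_\ell+\ell^k\OO_{K,\fl})^\times$. For large $k$ these are open subgroups of $\Gamma$, each of index $\ell$ in the previous one. Let $\mathfrak X_k$ be the set of characters of $\GG$ which extend $\chi_0$ and are trivial on $\Gamma_k$ but not on $\Gamma_{k-1}$. They are all conjugate under $\operatorname{Aut}(\C)$, and $\pi_i^{I_v}$ is stable under $\operatorname{Aut}(\C)$. So it is enough to show, for each $i$ and all large $k$, that $P_\chi\ne0$ on $\pi_i^{I_v}$ for some $\chi\in\mathfrak X_k$.

There is a vector in $\pi_i^{I_v}$, spherical at $\fl$, whose $\chi_0^{-1}$-component $c$ under $C$ is non-zero. At $v$ this holds because the translates of the Iwahori vector under $\T(F_v)$ span the Steinberg representation of $PGL_2(k_v)$, which contains every non-trivial character of the non-split torus. At split places it follows from the Kirillov model. At the remaining places the representation is trivial or an unramified principal series, and so has a vector fixed by the torus.

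Choose coordinates in which $\OO_{K,\fl}$ is generated by $\theta=\left(\begin{smallmatrix}0&1\\\epsilon&0\end{smallmatrix}\right)$, with $\epsilon$ a unit. Put $g_k=\operatorname{diag}(\ell^k,1)$ and $\mathbf n=\left(\begin{smallmatrix}1&1/\ell\\0&1\end{smallmatrix}\right)$. The function
$$t\mapsto\sum_j\chi_0(\delta_j)\,c(\delta_jtg_k)$$
is invariant under $\Gamma_k$. Suppose $P_\chi$ vanishes on $\pi_i^{I_v}$ for all $\chi\in\mathfrak X_k$. Then this function is invariant under $\Gamma_{k-1}$. Since $(1+\ell^{k-1}\theta)g_k\in g_k\mathbf n\,GL_2(\ZZ_\ell)$, the function $c'(g)=c(g)-c(g\mathbf n)$ satisfies
$$\sum_j\chi_0(\delta_j)\,c'(\delta_jtg_k)=0\qquad\text{for all }t\in\hat K^\times .$$
It is independent of $k$. It is also non-zero, as otherwise $c$ would be invariant under $SL_2(\Q_\ell)$.

For large $k$, Theorem \ref{cv} lets us move the first argument through its fibre of $\nu$ while keeping the others fixed. So $c'$ is constant on the fibre through each $tg_k$, and being cuspidal it vanishes there. If $\eta$ is the quadratic character of $K/F$, this means that $\eta\circ\nu$ is constant on the support of $c'$. Then $\pi_i\simeq\pi_i\otimes\eta$, which is false at $v$. This proves the existence of $\chi$.

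Choose $\phi_i$ with $P_\chi(c_i)\ne0$. The function $s\mapsto\int_{[\T]}c_1(t)c_2(ts)\,dt$ has the non-zero Fourier coefficient $\overline{P_\chi(c_1)}P_\chi(c_2)$. By weak approximation it is non-zero at some $s\in\T(\A)$. Translating $\phi_2$ by $s$, we may assume $\int_{[\T]}c_1c_2\ne0$.

Finally choose $\beta\in\OO_K$ such that $T=[1,\tr\beta,\nu(\beta)]$ is admissible, and a compact open order $R\subset\B$ containing $\beta$. Let $\Phi$ be the characteristic function of $(1+NR)\times(\beta+NR)$. The pairs $(P,\alpha)$ in \eqref{series} are $([z,g],g^{-1}\beta g)$, where $z$ is one of the two fixed points of $\beta$ in $\HH_v$ and $g\in\T(F)\backslash\G$. Let $H$ fix both $\phi_i$. If $N$ is sufficiently divisible, then $\Phi$ confines the image of $x$ to $H$, and confines $g$ to a non-empty open left $\T(\A)$-invariant subset of $\T(\A)H$. Since $\T(F_v)$ is transitive on the edges leaving $\red_vz$, the coefficient $\Theta(T)$ is a positive multiple of $\int_{[\T]}c_1c_2$.
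\end{proof}

\subsection{The new elements}

\begin{prop}\label{new}
Assume $(*)$ and let $v\in S$. There is an odd cycle $\xi\in\PP$ with $r_v(\xi)\ne0$ which is integral at all finite places other than $v$.
\end{prop}

\begin{proof}
Taking the odd part of a cycle does not change any $r_w$. By Lemma \ref{integral} and Section \ref{models}, it is therefore enough to find a cycle in $\PP$ with $r_v\ne0$ and $r_w=0$ for all other $w\in S$. Suppose there is none. Then there are rational numbers $\mu_w$, with $\mu_v=1$, and a linear form $U$ on the zero-cycles of $X$ such that
\begin{equation}\label{dual}
\sum_{w\in S}\mu_wr_w=U\circ\div\qquad\text{on }\PP .
\end{equation}
Dividing by the degrees of closed points, we view $U$ as a Galois-invariant function on $X(\bar F)$. We may replace it by its odd part, so that it vanishes on $E_1\times0$ and $0\times E_2$. Each $r_w$ vanishes on precycles supported on fibres. Applying \eqref{dual} to functions with divisor $[P+P']-[P]-[P']+[0]$ on fibres shows that $U$ is additive in each variable.

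For $\phi_i\in\Pi_i$, define a function $h$ on special points by
\begin{equation}\label{decomp}
U(\phi_1(P),\phi_2(P))=\sum_{w\in S}\mu_w\,u_w(\red_wP)+h(P).
\end{equation}
We claim that $h$ has Picard type. By \eqref{green} and \eqref{dual}, it kills the principal divisors in $\D_H$ when the $\phi_i$ are translates of the $\phi_i^0$. By bilinearity it does so for all $\phi_i$. Thus $h$ is a linear form on the image of $\D_H$ in
$$\Pic(M_H)\otimes\R=\R\omega\oplus\big(\Pic^0(M_H)\otimes\R\big).$$
This image is Hecke stable and contains a class of positive degree. It contains $\omega$, because the eigenvalue $\Nm\fl+1$ of $T_\fl$ on $\omega$ does not occur on $\Pic^0$. The number $h(\omega)/\deg\omega$ is independent of $H$ and is a $\G$-invariant bilinear form on $\Pi_1\times\Pi_2$. It vanishes, since $a_\fl(E_1)\ne a_\fl(E_2)$ for infinitely many $\fl$. This proves the claim.

Take $\phi_1,\phi_2,\Phi$ as in Proposition \ref{nonzero}. Put
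$$U_x(P)=U(\phi_1(P),\phi_2(Px)),\qquad A=I(U,\Phi).$$
Since $K_P^\times$ fixes $P$, we have $U_{(p+q\alpha)x}(P)=U_x(P)$. So \eqref{symm} gives
\begin{equation}\label{invariance}
A^\gamma=I(U,\Phi^\gamma)\qquad\text{for all }\gamma\in GL_2(\OO_{(S)}).
\end{equation}
In particular $A$ is invariant under a congruence subgroup of $GL_2(\OO)$. Apply \eqref{decomp} to $\phi_1$ and the translates of $\phi_2$. By \eqref{fj} and Proposition \ref{jacobi}, every $A^\gamma_m$ is a Jacobi cusp form. Its level is independent of $m$. Indeed $\alpha\mapsto\alpha x$ is an isometry from $(\B,m\det)$ to $(\B,\det)$ which carries $\Phi^\gamma_x$ to $\Phi^\gamma(x,\cdot)$, and there are only finitely many of the latter functions. By Proposition \ref{conv}, $A$ is a Hilbert--Siegel modular form.

The matrices $\gamma$ of Lemma \ref{theta} fix $A$ by \eqref{invariance}, and they preserve the Petersson product. Hence
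\begin{equation}\label{zero}
(q_v+1)\langle A,\Theta\rangle=\Big\langle A,\sum_\gamma\Theta^\gamma\Big\rangle=0 .
\end{equation}

Now fix $m$ and decompose the finitely many functions $\psi_{v,x}$ in \eqref{fj} into eigenvectors. This gives an orthogonal decomposition $\Theta_m=\sum_\sigma\Theta_m^\sigma$ in which every $\sigma$ is unramified at $v$. The terms $h$ and $u_w$, $w\ne v$, of \eqref{decomp} involve only representations which are Steinberg at $v$. Their contribution to $A_m$ is therefore orthogonal to $\Theta_m$. The contribution of $u_v$ is given by \eqref{laplace}, and we find
$$\langle A_m,\Theta_m\rangle=\sum_\sigma\frac{\|\Theta_m^\sigma\|^2}{2(q_v+1-a_v(\sigma))}\ \ge\ \frac{\|\Theta_m\|^2}{4(q_v+1)} .$$
Lemma \ref{rankin}, applied to $A-\Theta/(4q_v+4)$ and $\Theta$, gives
$$\langle A,\Theta\rangle\ge\frac{\|\Theta\|^2}{4(q_v+1)}>0 .$$
This contradicts \eqref{zero}.
\end{proof}

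\subsection{Surjectivity of the boundary map}\label{surj}

We now drop $(*)$. The element of Proposition \ref{new} has a boundary at only one place, so nothing can cancel when we take its norm to a subfield.

\begin{thm}\label{main}
Let $E_1$ and $E_2$ be elliptic curves over a totally real field $F$. Let $v$ be a finite place at which both are semi-stable and at least one has bad reduction. Then every element of $PCH^1(\XX_v)$ is of the form $\partial_v\xi$, where $\xi\in CH^2(E_1\times E_2,1)\otimes\Q$ is defined over $F$ and is integral at every finite place other than $v$.
\end{thm}

\begin{proof}
Let $a\in F^\times$ generate a positive power of the prime $v$. The elements $(E_1\times0,a)$ and $(0\times E_2,a)$ are integral away from $v$ and bound non-zero multiples of $\bar\E_1$ and $\bar\E_2$. By Section \ref{models}, we may assume that both curves are multiplicative at $v$ with $\epsilon_1=\epsilon_2$. We must find $\xi$, integral away from $v$, with $r_v(\xi)\ne0$.

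We first find an odd element $\xi'$ with these properties over some finite extension $F'$, at a place $v'$ above $v$. Suppose there is an isogeny $\lambda:E_1\to E_2$ over such an extension, with graph $\Gamma_\lambda$. Take $\xi'=(\Gamma_\lambda,a')-(\Gamma_{-\lambda},a')$, where $a'$ generates a positive power of $v'$. On $\Gamma_\lambda$ the slope $dt_2/dt_1$ is a non-zero constant, so $r_{v'}(\xi')\ne0$.

Suppose instead that the curves are not isogenous over $\bar F$. By weak approximation and Krasner's lemma, there is a totally real extension over which their reduction is everywhere good or split multiplicative. They have no complex multiplication, so by potential modularity \cite[Theorem 5.4.1]{blggt} both become modular over a further totally real extension. Finally take a totally real quadratic extension in which one place of common multiplicative reduction is inert and all the others split. The curves remain modular by cyclic base change. The resulting field $F'$ satisfies $(*)$, and Proposition \ref{new} gives $\xi'$.

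Let $\xi$ be the norm of $\xi'$ to $F$. It is odd. Over a large finite extension $L$ of $F_w$, it is the sum of the images of $\xi'$ under the $F$-embeddings $F'\to L$. The embeddings which do not induce $v'$ contribute no boundary. In particular $\xi$ is integral at every $w\ne v$. The embeddings which induce $v'$ are conjugate under the Galois group of $F_v$, which acts on $r$ through $\epsilon_1\epsilon_2=1$. So they all make the same non-zero contribution to $r_v(\xi)$.
\end{proof}

\section{Final Remarks}

Let $E_1$ and $E_2$ be elliptic curves over $\Q$ which are not isogenous over $\bar\Q$, and let $L(s)$ be the $L$-function of $h^1(E_1)\otimes h^1(E_2)$. It has a simple zero at $s=1$. The odd part of $H^3_\D(X_\R,\R(2))$ is a line. Let $r_\infty$ be the real regulator, expressed in Beilinson's rational structure on this line. Beilinson \cite[\S6]{beil} constructed an odd element $\xi_\infty$ with $r_\infty(\xi_\infty)\in L'(1)\Q^\times$, and Scholl \cite{sch1,sch2} proved that it is integral at all primes.

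\begin{cor}
Let $S$ be any set of primes of bad semi-stable reduction of $X$, and let $L_S(s)$ be $L(s)$ without its Euler factors at $S$. Let $p_1,\dots,p_k$ be the primes in $S$ at which both curves are multiplicative and $a_p(E_1)=a_p(E_2)$. Then $L_S(s)$ has a zero of order $k+1$ at $s=1$. There is a $(k+1)$-dimensional space of odd elements of $CH^2(X,1)\otimes\Q$, integral outside $S$, on which the regulator
$$(r_\infty,\ r_{p_1}\log p_1,\ \dots,\ r_{p_k}\log p_k)$$
has determinant in $L_S^{(k+1)}(1)\,\Q^\times$.
\end{cor}

\begin{proof}
The inverse Euler factor at $p_j$ is $(1-p_j^{-s})(1-p_j^{1-s})$. At the other primes of $S$ it takes a non-zero rational value at $s=1$. So the order of vanishing is $k+1$, and the leading coefficient lies in $L'(1)\prod\log p_j\cdot\Q^\times$. Take $\xi_\infty$ together with the odd elements constructed in Theorem \ref{main} at $p_1,\dots,p_k$. Their regulator matrix is triangular and has the required determinant.
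\end{proof}

This is the weak form of the $S$-integral conjecture, in that it gives no upper bound for the rank. For curves over a totally real field which are semi-stable everywhere, Theorem \ref{main} also shows that $PCH^1(\XX_v)$ maps to zero in $CH^2(\XX)\otimes\Q$ for every bad place $v$, where $\XX$ is now the regular model over $\OO$.

The proof of Proposition \ref{new} gives no formula for the elements. It also leaves open $(\mathrm G_v)$ at a good place where two curves that are not geometrically isogenous acquire isogenous reductions. For semi-stable curves over a totally real field these are the only places that remain. By Lemma \ref{integral}, they cannot be reached with Hecke curves and fibres alone.

\end{document}
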